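\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\lct}{lct}

\title{Complete bipartite graphs from exceptional hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider graphs over $\mathbb F_q$ which are defined by polynomials of bounded complexity and have $O(q^s)$ vertices and $\Omega(q^{2s-1})$ edges. We prove that, in large characteristic, every such graph contains $K_{s,t}$ with $t$ exponential in $s$, and contains $K_{s,s}$ whenever $s\ge4$. Hence Bukh's exponential bound in the Zarankiewicz problem is optimal for these constructions, up to the base. We also show that, for every $s\ge 3$, the projective norm graphs of large characteristic contain $K_{s,(s-1)!}$.
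\end{abstract}

{\bf Keywords:} Zarankiewicz problem, algebraic graphs, exceptional covers, norm graphs.

\section{Introduction}

Let $q$ be a power of a prime $p$. A bipartite graph is \emph{algebraic over $\mathbb F_q$, of complexity at most $C$}, if its two vertex classes lie in $\mathbb F_q^C$, and if they and the edge set are defined by Boolean combinations of at most $C$ polynomial equations over $\mathbb F_q$ of degree at most $C$; compare \cite{ST}. A \emph{biclique} is a complete bipartite subgraph $K_{s,t}$.

A graph on $\nu$ vertices with no $K_{s,t}$ has $O(\nu^{2-1/s})$ edges \cite{KST}. The Zarankiewicz problem asks whether this is sharp for all $t\ge s$. It is sharp for $s=2$ and $s=3$ \cite{KST,Brown}. The norm graphs of \cite{KRS,ARS} show that it is sharp for $t>(s-1)!$, and Bukh \cite{Bukh} lowered this threshold to $9^{s+o(s)}$. All these examples are algebraic, with about $q^s$ vertices and $q^{2s-1}$ edges. This raises two questions. Can a graph of this kind avoid $K_{s,s}$ for some $s\ge4$? Can it at least avoid $K_{s,t}$ with $t$ subexponential in $s$?

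The closest earlier work is by Blagojevi\'c, Bukh, and Karasev \cite{BBK}. They found grids in real hypersurfaces by topological methods, and deduced that the examples for $s=2,3$ have no direct analogue for $K_{s,s}$ with $s\ge4$. A real or complex grid need not give a grid over $\mathbb F_q$, so their method does not cover graphs whose bicliques appear only over an extension field. This possibility matters: Brown's graph has no $K_{3,3}$, but it has infinite bicliques over $\overline{\mathbb F}_q$. As far as we know, no superpolynomial lower bound on $t$ was available.

We answer both questions in the negative in large characteristic, and in particular over all large prime fields.

\begin{theorem}\label{main}
For all integers $s\ge2$ and $C\ge1$ there exists $p_0$ with the following property. Let $p\ge p_0$, and let $\Gamma$ be an algebraic graph over $\mathbb F_q$ of complexity at most $C$, with at most $Cq^s$ vertices and at least $q^{2s-1}/C$ edges. Then:
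\begin{enumerate}[i)]
\item $\Gamma$ contains $K_{s,t}$ with $t\ge 1.07^s/3$;
\item if $s\ge4$, then $\Gamma$ contains $K_{s,s}$.
\end{enumerate}
\end{theorem}

Non-bipartite graphs are included by taking the bipartite double cover. The theorem is about algebraic graphs of this size only. It does not determine the Tur\'an number of $K_{s,s}$, and it says nothing about a fixed characteristic.

The projective norm graph $\mathrm{NG}(q,s)$ has vertex set $\mathbb F_{q^{s-1}}\times\mathbb F_q^*$. Distinct vertices $(A,a)$ and $(B,b)$ are adjacent when the norm of $A+B$ equals $ab$. This graph has no $K_{s,(s-1)!+1}$ \cite{ARS}. Copies of $K_{4,6}$ in $\mathrm{NG}(q,4)$ were found in \cite{Grosu,BMRS}, and the corresponding question for $s\ge5$ was left open there.

\begin{theorem}\label{norm}
Let $s\ge3$. If $p$ is large enough in terms of $s$, then $\mathrm{NG}(q,s)$ contains $K_{s,(s-1)!}$.
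\end{theorem}

Our first step, the reduction to exceptionality, follows one applied to complete permutation monomials by Bartoli, Giulietti, Quoos, and Zini \cite{BGQZ}. There the Weil bound turns a counting condition into exceptionality, that is, into the absence of certain absolutely irreducible varieties over $\mathbb F_q$. The problem is then decided by the structure of the exceptional objects and by the orbits of the Frobenius map on a set of roots. Here a graph without large bicliques gives what we call an \emph{exceptional hypersurface}, to which we attach degrees $M_1,\ldots,M_{s-1}$. A study of Frobenius orbits produces a $K_{s,M_d}$ for each $d$, and exceptionality forces some $M_d$ to be large.

Three further ideas are borrowed. The monodromy argument adapts the proof of Harris's uniform position theorem \cite[Chapter III]{ACGH}. The use of log canonical centres to find absolutely irreducible subvarieties is inspired by Koll\'ar \cite{Kollar}. Jets modulo Frobenius powers were studied by Musta\c t\u a and Schwede \cite{MS}.

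The degrees $M_d$ are defined in Section \ref{sec:prel}, and the bicliques are constructed in Section \ref{sec:sections}; see Theorem \ref{biclique}. Sections \ref{sec:exp} and \ref{sec:ss} contain the two lower bounds, Theorems \ref{exponential} and \ref{diagonal}. Norm graphs are treated in Section \ref{sec:norm}.

\section{Preliminaries}\label{sec:prel}

From now on $n=s-1$, and $F$ is a nonprincipal ultraproduct of finite fields whose characteristics tend to infinity. Thus $F$ has characteristic zero. We use the following standard consequences of the Lang--Weil bound; see \cite{FJ}.
\begin{enumerate}[(F1)]
\item An absolutely irreducible $F$-variety has $F$-points which are generic over any prescribed countable field of definition.
\item A system of polynomial equations and inequations over $F$ which is solvable in $F((\varepsilon))$ is solvable in $F$.
\item (Chebotarev.) For a finite \'etale cover of a smooth absolutely irreducible $F$-variety, with geometric monodromy group $G$, every element of the Frobenius coset $\sigma G$ is a Frobenius element at some $F$-point.
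\end{enumerate}
Recall also that an irreducible $F$-variety which is normal at an $F$-point is absolutely irreducible.

\begin{definition}
Let $X$ and $Y$ be absolutely irreducible $F$-varieties of dimension $s$. Let $Z\subset X\times Y$ be a locally closed, absolutely irreducible $F$-variety of dimension $2s-1$. We call $Z$ an exceptional hypersurface if it contains no dense open subset of a product $S\times W$, where $S\subset X$ and $W\subset Y$ are absolutely irreducible $F$-varieties of positive dimension.
\end{definition}

Let $\Gamma(Z)$ be the graph with vertex classes $X(F)$, $Y(F)$ and edge set $Z(F)$.

\begin{proposition}\label{reduction}
Fix $s\ge2$ and $t$. Suppose that $\Gamma(Z)$ contains $K_{s,t}$ for every $F$ and every exceptional hypersurface $Z$. Then, for each $C$ and all large $p$, every graph as in Theorem \ref{main} contains $K_{s,t}$.
\end{proposition}

\begin{proof}
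Otherwise take an ultraproduct of counterexamples with $p\to\infty$. It has no $K_{s,t}$. By the Lang--Weil bound, its edge set contains $Z(F)$ for an absolutely irreducible $Z$ of dimension at least $2s-1$, and the closures $X$, $Y$ of the projections of $Z$ have dimension at most $s$.

If $Z$ contained a dense open subset of a product $S\times W$ as above, then independent generic $F$-points of $S$ and $W$ would give arbitrarily large bicliques. So there is no such product. In particular $Z$ is not dense in $X\times Y$. Hence $\dim X=\dim Y=s$, $\dim Z=2s-1$, and $Z$ is exceptional. This contradicts the hypothesis.
\end{proof}

Fix an exceptional hypersurface $Z$. It dominates both factors, since otherwise it would be dense in a product. Write
$$H_x=\{y:(x,y)\in Z\},\qquad H^y=\{x:(x,y)\in Z\}.$$
We may shrink $X$, $Y$, and $Z$. We may also replace $Y$ by a variety whose function field is the algebraic closure of $F(Y)$ in $F(Z)$. Indeed, $Z$ embeds in the old product, so distinct new neighbours of a vertex $x$ have distinct old images. We therefore assume that $X$, $Y$, and both projections of $Z$ are smooth, and that every $H^y$ is absolutely irreducible.

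The letter $f$ always denotes a local equation of $Z$. There are two Gauss maps between varieties of dimension $n$:
$$\gamma_x:H_x\to\PP(T_x^*X),\quad y\mapsto[d_xf],\qquad\quad \gamma^y:H^y\to\PP(T_y^*Y),\quad x\mapsto[d_yf].$$

\begin{proposition}\label{gauss}
After shrinking $Z$, all the maps $\gamma_x$ and $\gamma^y$ are \'etale.
\end{proposition}

\begin{proof}
The form $\theta=d_xf|_Z$ has kernel $TH^y\oplus TH_x$. Both summands are isotropic for $d\theta$, which pairs them by the mixed Hessian of $f$. The two kernels $\mathcal A\subset TH^y$ and $\mathcal B\subset TH_x$ of this pairing are the kernels of $d\gamma^y$ and $d\gamma_x$. They have the same rank $\rho$, which we may assume constant.

The distribution $\mathcal A\oplus\mathcal B$ is the Cauchy characteristic distribution of $\theta$, so it is integrable. Its formal leaf at a point $(x,y)\in Z(F)$ has dimension $2\rho$, and projects to each factor with constant rank $\rho$. Hence the leaf is the product of its two projections. These projections are the completions of the fibre $S$ of $\gamma^y$ at $x$ and of the fibre $W$ of $\gamma_x$ at $y$. The components of $S$ and $W$ at these smooth $F$-points are absolutely irreducible, and $f$ vanishes on their product. Since $Z$ is exceptional, $\rho=0$.
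\end{proof}

Choose a generic $y\in Y(F)$, and independent generic points $x_0,\ldots,x_{n-1}$ of $H^y(F)$. By Proposition \ref{gauss}, the hypersurfaces $H_{x_i}$ are transversal at $y$.

\begin{definition}
For $1\le d\le n$, let $V_d$ be the component of $H_{x_0}\cap\cdots\cap H_{x_{n-d}}$ through $y$. Put $\gamma=\gamma_{x_0}$. We denote by $\overline V_d\subset\PP^n$ the closure of $\gamma(V_d)$, and by $M_d$ its degree.
\end{definition}

Both $V_d$ and $\overline V_d$ are absolutely irreducible of dimension $d$, and $M_n=1$. By transversality, $(x_0,\ldots,x_{n-d})$ is generic in $X^{n-d+1}$. Moreover $y$ is generic in $V_d$ over the algebraic closure $k_d$ of a field of definition of $Z,x_0,\ldots,x_{n-d}$.

Let $d\ge2$. The preimage $Z_d$ of $V_d$ in $Z$ is absolutely irreducible and dominates $X$. Let $B$ be a smooth variety whose function field is the algebraic closure of $F(X)$ in $F(Z_d)$. Its general points $\mu$ parametrize the pairs $(x,D_\mu)$, where $D_\mu$ is an irreducible component of $V_d\cap H_x$. The point $(x_{n-d+1},y)$ is generic in $Z_d$, so $V_{d-1}$ is a generic member of this family. In particular, the closure of $\gamma(D_\mu)$ has degree $M_{d-1}$ for general $\mu$.

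\section{Bicliques from linear sections}\label{sec:sections}

The goal of this section is the following result.

\begin{theorem}\label{biclique}
For each $1\le d\le n$, the graph $\Gamma(Z)$ contains $K_{s,M_d}$.
\end{theorem}

The map $V_d\to\overline V_d$ need not be birational, so rational points of a linear section need not lift. The next proof distinguishes whether or not the relevant cover is exceptional in the usual sense; see \cite{GTZ}.

\begin{proposition}\label{section}
Let $V$ be a smooth absolutely irreducible $F$-variety of dimension $d\ge1$. Let $\gamma:V\to\PP^n$ be a generically finite $F$-morphism whose image has degree $M$. Then there are $d$ hyperplanes over $F$ whose pull-backs meet transversally in at least $M$ points of $V(F)$.
\end{proposition}

\begin{proof}
By Bertini's theorem we may cut with $d-1$ general hyperplanes and assume that $V$ is a curve. The case $M=1$ is clear, so let $M\ge2$. Consider the cover of the dual projective space given by the pairs $(\Pi,v)$ with $\gamma(v)\in\Pi$. Its geometric monodromy group $G$ is transitive. It preserves a system of $M$ blocks, namely the fibres of $\gamma$.

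In characteristic zero, a general tangent hyperplane of the image curve has one simple tangency, is transversal elsewhere, and avoids any prescribed finite set. The local monodromy there is an involution which interchanges two blocks and fixes all other points. Call such an element a \emph{swap}. The triples $(\Pi,v,v')$ with $\gamma(v)\ne\gamma(v')$ in $\Pi$ form a projective bundle over an open subset of $V\times V$, hence an irreducible variety. So $G$ is transitive on ordered pairs of points in different blocks, and any two such points are interchanged by a swap in $G$.

Suppose that $g\in\sigma G$ has a fixed point in each of $i\le M-2$ blocks. Take a point $\omega$ in one of the remaining blocks. A product of at most two swaps among the remaining blocks sends $g\omega$ to $\omega$. After multiplying $g$ by this product, we keep the fixed points in the first $i$ blocks and also fix $\omega$. We can repeat this until $M-1$ blocks contain fixed points. There are two cases.
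\begin{itemize}
\item Some $g\in\sigma G$ fixes two points of one block. Starting from $g$, we reach an element with at least $2+(M-2)=M$ fixed points.
\item No element of $\sigma G$ fixes two points of one block; this is the exceptional case. The elements of $\sigma G$ which stabilize a given block form a coset of a group transitive on that block. Their average number of fixed points in it is $1$, so each has exactly one. An element with fixed points in $M-1$ blocks stabilizes the last block, and so has $M$ fixed points.
\end{itemize}
The claim now follows from (F3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{biclique}]
Apply Proposition \ref{section} to the smooth locus of $V_d$. We get points $y_1,\ldots,y_{M_d}\in V_d(F)$, and hyperplanes given by independent vectors $\xi_1,\ldots,\xi_d\in T_{x_0}X$. Choose arcs $x_i'\in X(F[[\varepsilon]])$ through $x_0$ with tangent vectors $\xi_i$.

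Since $f(x_0,\cdot)$ vanishes on $V_d$, the equations
$$\varepsilon^{-1}f(x_i',v)=0,\qquad i=1,\ldots,d,\quad v\in V_d,$$
reduce modulo $\varepsilon$ to $d_xf(x_0,v)(\xi_i)=0$. Each $y_j$ is a simple solution of the reduced system, so it lifts to $V_d(F[[\varepsilon]])$ by Hensel's lemma. The $M_d$ lifts are adjacent to the $s$ distinct vertices $x_0,\ldots,x_{n-d},x_1',\ldots,x_d'$. By (F2), such a biclique exists over $F$.
\end{proof}

\section{Bicliques of exponential size}\label{sec:exp}

Together with Proposition \ref{reduction} and Theorem \ref{biclique}, the next bound proves part i) of Theorem \ref{main}.

\begin{theorem}\label{exponential}
For $1\le j\le n$ we have $M_j\ge\frac12\cdot1.23^{\,j\ln(n/j)}$. In particular, $M_j\ge1.07^s/3$ for $j=\lceil n/e\rceil$.
\end{theorem}

Let $I$ be a nonzero proper ideal in the local ring of a smooth point $y$, in characteristic zero, and let $\mm$ be the maximal ideal. The log canonical threshold $\lct(I)$ is the minimum of $a(v)/v(I)$. Here $v$ runs over the divisorial valuations whose centre contains $y$, and $a(v)$ is the log discrepancy. The centres of the valuations attaining the minimum are the \emph{lc centres} of $I$. They lie in the zero set of $I$, and $\lct(I)$ is at most the height of $I$. We need two known results.
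\begin{enumerate}[(L1)]
\item There is a unique minimal lc centre through $y$, and it is normal at $y$. This is \cite[Proposition 1.5 and Theorem 1.6]{Kaw}, applied to the divisor of a product of many general elements of $I$.
\item Fix a rational $b>0$, and spread out the data over a finitely generated $\mathbb Z$-algebra $R$. At every closed point of a dense open subset of $\operatorname{Spec}R$ the following holds, where $Q$ denotes a power of the characteristic and $\mm^{[Q]}$ is generated by the $Q$-th powers of elements of $\mm$. If $b<\lct(I)$, then $I^{\lceil bQ\rceil}\not\subset\mm^{[Q]}$ for all large $Q$. If $b>\lct(I)$, then $I^{\lceil bQ\rceil}\subset\mm^{[Q]}$ for all $Q$. This follows from the reduction of multiplier ideals to test ideals \cite[Theorem 6.8]{HY}, with test ideals described as in \cite{BMS}.
\end{enumerate}

\subsection{A generic point as an lc centre}

\begin{proposition}\label{jets}
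Let $V$ be a smooth projective variety of dimension $d$ over an algebraically closed field $k$ of characteristic zero, and let $D$ be a nef divisor. Let $\Omega\supset k$ be an algebraically closed field, and let $y\in V(\Omega)$ be generic over $k$. Suppose that $I\subset\OO_{V_\Omega,y}$ is generated by local equations of effective divisors algebraically equivalent to $D$. If $\{y\}$ is an lc centre of $I$, then
$$D^d\ge d!/\lct(I)^d.$$
\end{proposition}

\begin{proof}
Put $\lambda=\lct(I)$. Fix a very ample divisor $A$ on $V$, and local parameters $u_1,\ldots,u_d$ at $y$ which are equations of members of $|A|$. Fix $N\ge1$. A valuation centred at $y$ computes $\lambda$, so there is a rational number $b$ with
$$\lct(I^N\mm)<b<\lambda/N=\lct(I^N).$$

Spread out $V$, $D$, and $A$ over a finitely generated ring $R_0\subset k$, and the remaining data over a finitely generated ring $R\supset R_0$. We may assume that $R$ is smooth over $R_0$ and that $ND+2A$ is relatively ample. As $y$ is generic, we may also assume that $y:\operatorname{Spec}R\to V_{R_0}$ is flat. Finally, we arrange that (L2) holds for $I^N$ and $I^N\mm$ at all closed points.

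Take a nonempty fibre of $\operatorname{Spec}R$ over a closed point of $\operatorname{Spec}R_0$, with finite residue field $\kappa$. Let $\Omega'$ be the function field of a component of this fibre. By flatness, $y$ gives an embedding of $K=\kappa(V_\kappa)$ in $\Omega'$. For large $Q$ and $r=\lceil bQ\rceil$, we have over $\Omega'$
$$I^{Nr}\not\subset\mm^{[Q]},\qquad I^{Nr}\mm^r\subset\mm^{[Q]}.$$
Indeed, the first relation holds at some closed point of the component, and the second holds at all of them.

Choose a product of $Nr$ of the given generators of $I$ which is not in $\mm^{[Q]}$. Multiply it by a monomial in the $u_i$ of the largest degree $r'$ for which the product stays outside $\mm^{[Q]}$. Then $r'<r$, and the result $g$ is a nonzero element of
$$\OO_{V_{\Omega'},y}/\mm^{[Q]}=K\otimes_{K^Q}\Omega'$$
which is annihilated by $\mm$. It is represented by a local equation of an effective divisor $E$ algebraically equivalent to $NrD+r'A$.

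Let $L=\OO(r(ND+2A))$. Then $L(-E)$ is algebraically equivalent to $(2r-r')A$. Algebraically trivial line bundles form a bounded family, so $L(-E)$ is globally generated when $r$ is large. After multiplying $g$ by a unit, we may therefore assume that it comes from
$$H^0(V_{\Omega'},L)=H^0(V_\kappa,L)\otimes_\kappa\Omega'.$$
Here we regard $H^0(V_\kappa,L)$ as a subspace of $K$.

Let $U$ be the smallest $K^Q$-subspace of $K$ with $g\in U\otimes_{K^Q}\Omega'$. Its dimension is positive and at most $h^0(V_\kappa,L)$. For $c\in K^*$, the element $c\otimes1-1\otimes c$ lies in $\mm$. Hence $(c\otimes1)g=(1\otimes c)g$, which gives $cU=U$. It follows that $U=K$, and so
$$Q^d=[K:K^Q]\le h^0(V_\kappa,L)=\frac{r^d}{d!}(ND+2A)^d+O(r^{d-1}).$$
Letting $Q\to\infty$ gives $d!\le b^d(ND+2A)^d\le\lambda^d(D+2A/N)^d$. These intersection numbers are the same in characteristic zero, so we may let $N\to\infty$.
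\end{proof}

\subsection{The growth of the degrees}

\begin{proposition}\label{step}
For $2\le d\le n$ we have $M_{d-1}^{\,d}\ge\frac12\cdot1.23^d\,M_d^{\,d-1}$.
\end{proposition}

\begin{proof}
Resolve the singularities of $\overline V_d$ over $k_d$, and then principalize the base ideal of the family of divisors $\overline{\gamma(D_\mu)}$. On the resulting smooth projective variety $\widetilde V$, the moving parts $\widetilde D_\mu$ form an irreducible algebraic family without base points. Their class $D$ is therefore nef, and $d$ general members meet properly. Put $\delta=D^d$, and let $\Lambda$ be the pull-back of the hyperplane class. Then $\Lambda^d=M_d$ and $D\cdot\Lambda^{d-1}=M_{d-1}$. The Khovanskii--Teissier inequality \cite[Theorem 1.6.1]{Laz} gives
$$M_{d-1}^{\,d}\ge\delta\,M_d^{\,d-1}.$$
It remains to show that $\delta\ge\frac12\cdot1.23^d$.

Put $x=x_{n-d+1}$. Consider the rational map $H^y\dashrightarrow\PP(T_y^*V_d)$ which sends $x'$ to the tangent hyperplane of $V_d\cap H_{x'}$ at $y$. By Proposition \ref{gauss} it is smooth at $x$. So the component $S$ of its fibre through $x$ is absolutely irreducible, of dimension $n-d+1\ge1$.

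Take the local equation $f$ at $(x,y)$ to be regular on a product of affine open sets. As $x'$ runs over $S(\overline F)$, the functions $f(x',\cdot)|_{V_d}$ span a finite-dimensional space defined over $F$. This space is already spanned by the functions attached to generic points of $S$. Let $I$ be the ideal that it generates at $y$, and let $h$ be the height of $I$.

The map $V_d\dashrightarrow\widetilde V$ is \'etale at $y$, and the image $\widetilde y$ of $y$ is generic over $k_d$. If $x'$ is generic in $S$ or in $H^y$, then $(x',y)$ is generic in $Z_d$. In that case $f(x',\cdot)|_{V_d}$ is, up to a unit, the pull-back of a local equation of some $\widetilde D_\mu$ at $\widetilde y$. We obtain two bounds.
\begin{itemize}
\item $\delta\ge2^{h-1}$. Take $h$ independent generic points of $S$. The corresponding functions generate an ideal of height $h$, because no germ of smaller codimension lies in the zero set of $I$. Add $d-h$ generic points of $H^y$. The functions attached to $H^y$ generate $\mm$, so the $d$ chosen functions have an isolated common zero at $y$. The first $h$ of them have proportional linear parts, so $h-1$ of them can be replaced by elements of $\mm^2$. Hence the multiplicity of this zero is at least $2^{h-1}$. When the $d$ divisors $\widetilde D_\mu$ are deformed to general ones, an isolated intersection point splits into points of the same total multiplicity. The bound follows.

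\item $\delta\ge d!/h^d$. Let $W$ be the minimal lc centre of $I$. By (L1) it is invariant under the Galois group, so it is an absolutely irreducible $F$-variety. The function $f$ vanishes on $S\times W$, which contains $(x,y)$. Since $Z$ is exceptional, $W=\{y\}$. Thresholds and lc centres are compatible with \'etale maps, so Proposition \ref{jets} applies at $\widetilde y$. The bound follows from $\lct(I)\le h$.
\end{itemize}
If $h\ge0.299\,d$, the first bound suffices, since $2^{0.299}>1.23$. Otherwise the second bound and $d!\ge(d/e)^d$ give $\delta\ge(0.299\,e)^{-d}>1.23^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exponential}]
By Proposition \ref{step},
$$\frac{\ln M_{d-1}}{d-1}-\frac{\ln M_d}{d}\ge\frac{\ln1.23}{d-1}-\frac{\ln2}{d(d-1)}.$$
Summing over $j<d\le n$ and using $M_n=1$, we get
$$\ln M_j\ge j\ln(n/j)\ln1.23-\ln2.$$
The function $j\mapsto j\ln(n/j)$ has derivative at least $-1$ on $(0,n]$. So its value at $j=\lceil n/e\rceil$ is at least $n/e-1$. Since $1.23^{1/e}>1.07$, this gives $M_j\ge1.07^{s-1}/2.46\ge1.07^s/3$.
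\end{proof}

\section{The case $t=s$}\label{sec:ss}

In this section $s\ge4$, so $n\ge3$. We write $V$ for the smooth locus of the surface $V_2$, and $D_\mu$ for the curves on it defined in Section \ref{sec:prel}. Part ii) of Theorem \ref{main} follows from Proposition \ref{reduction}, Theorem \ref{biclique}, and the next result.

\begin{theorem}\label{diagonal}
If $s\ge4$, then $M_1\ge s$.
\end{theorem}

\begin{proposition}\label{span}
The curves $D_\mu$ form a family of dimension $s$, and $\overline V_1$ spans $\PP^n$.
\end{proposition}

\begin{proof}
The curve $V_1$ corresponds to a generic $F$-point of $B$ over $x_{n-1}$. The fibre of $\mu\mapsto D_\mu$ through this point is smooth there. If it had positive dimension, its component would map onto an absolutely irreducible $S\subset X$ with $S\times V_1$ generically contained in $Z$. This is excluded, so the map is generically finite.

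In characteristic zero its differential is then injective at a generic point. This says that no nonzero $\xi\in T_{x_{n-1}}X$ satisfies $d_xf(x_{n-1},v)(\xi)=0$ for all $v\in V_1$. The points $x_0,\ldots,x_{n-1}$ play symmetric roles in the definition of $V_1$, so the same holds for $x_0$.
\end{proof}

For $r\in\{1,2\}$ put
$$\mathcal Q=\{(x,v_0,\ldots,v_r)\in X\times V^{r+1}:\ v_0,\ldots,v_r\in H_x\}.$$
The projection $\mathcal Q\to V^{r+1}$ is smooth at $(x_0,v_0,\ldots,v_r)$ whenever the points $\gamma(v_i)$ are linearly independent. By Proposition \ref{span}, this holds for general $v_i$. Hence a unique component $\mathcal Q_0$ of $\mathcal Q$ contains $\{x_0\}\times V^{r+1}$, and it has dimension $s+r+1$.

\begin{proposition}\label{same}
If $x\in X$ is general and $(x,v_0,\ldots,v_r)\in\mathcal Q_0$, then $v_0,\ldots,v_r$ lie on a single curve $D_\mu$, with $\mu$ over $x$.
\end{proposition}

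\begin{proof}
Let $\mathcal P\subset\mathcal Q$ be the closure of the set of tuples with this property. It is irreducible of dimension $s+r+1$. So it is enough to show that $\mathcal P$ contains $(x_0,v_0,\ldots,v_r)$ for general $v_i$.

Since $r+1\le n$ and $\overline V_2$ spans $\PP^n$, a general tuple $(v_i)$ is obtained by choosing general points on the pull-back $\mathcal C\subset V$ of a general hyperplane $\xi$. By Bertini's theorem, $\mathcal C$ is smooth and irreducible. Take a general arc $x(\varepsilon)$ through $x_0$ with tangent vector $\xi$. The equations $\varepsilon^{-1}f(x(\varepsilon),v)=0$ define a model of $V\cap H_{x(\varepsilon)}$ over $\overline F[[\varepsilon]]$, which is smooth along its special fibre $\mathcal C$.

After a finite base change, some geometric component of the generic fibre has a closure which meets $\mathcal C$. This closure has a special fibre of dimension one, so it contains $\mathcal C$. Thus $(x_0,v_0,\ldots,v_r)\in\mathcal P$.
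\end{proof}

\begin{proof}[Proof of Theorem \ref{diagonal}]
Suppose that $M_1\le n$. By Proposition \ref{span}, $\overline V_1$ is a rational normal curve. Its strict transform $D$ on an $F$-resolution $\widetilde V$ of $\overline V_2$ is a smooth rational curve moving in a family of dimension $n+1$. Its normal bundle thus has at least $n+1$ independent sections, so $D^2\ge n\ge3$.

It follows that $\widetilde V$ is geometrically rational, and $H^1(\widetilde V,\OO)=0$. Restriction to $D$ shows that $|D|$ has no base points and has dimension $D^2+1$. So $|D|$ maps $\widetilde V$ birationally onto a surface of minimal degree $D^2$. By del Pezzo's theorem \cite{EH}, there are two possibilities.
\begin{itemize}
\item The surface is a rational normal scroll, possibly a cone. As its degree is at least $3$, exactly one of its lines passes through the image of $y$. This line is defined over $F$. It gives a curve $\ell\subset\widetilde V$ with $D\cdot\ell=1$.
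\item The surface is a Veronese surface. It has an $F$-point, so it is isomorphic to $\PP^2$ over $F$. A general line of this plane through the image of $y$ gives a curve $\ell$ with $D\cdot\ell=2$. The image of $\ell$ in $\PP^n$ is not a line. Otherwise two general points of $\overline V_2$ would be joined by a line inside $\overline V_2$, and $\overline V_2$ would be a plane.
\end{itemize}

Put $r=D\cdot\ell$, and let $W$ be the component through $y$ of the preimage of $\ell$ in $V$. It is absolutely irreducible. In both cases we can choose general points $w_0,\ldots,w_r\in W(F)$ with $\gamma(w_0),\ldots,\gamma(w_r)$ linearly independent. Let $S$ be the component of $H^{w_0}\cap\cdots\cap H^{w_r}$ through $x_0$. It is smooth at $x_0$, hence absolutely irreducible, and its dimension is $s-r-1\ge1$. Since $Z$ is exceptional, $W\cap H_x$ is finite for general $x\in S$.

The variety $\mathcal Q_0\cap(X\times W^{r+1})$ is smooth of dimension $s$ at $(x_0,w_0,\ldots,w_r)$. Its component at this point contains $S\times\{(w_0,\ldots,w_r)\}$. So this component has a finite nonempty fibre over a general point of $S$, and therefore it dominates $X$. By Proposition \ref{same}, a general $D_\mu$ now contains $r+1$ points of $W$ with distinct images in $\ell$. This contradicts $D\cdot\ell=r$.
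\end{proof}

\begin{remark}
For $s=3$ the surface of minimal degree can be a quadric, and the Frobenius map can interchange its two rulings. This is what happens in Brown's graph.
\end{remark}

\section{Bicliques in projective norm graphs}\label{sec:norm}

Here we apply Theorem \ref{biclique} by computing $M_1$ exactly.

\begin{proof}[Proof of Theorem \ref{norm}]
Suppose that the statement fails. As in Proposition \ref{reduction}, the double covers of a sequence of counterexamples give an exceptional hypersurface. In suitable linear coordinates over $\overline F$, its equation is
$$\prod_{i=1}^n(A_i+B_i)=ab.$$
By Theorem \ref{biclique}, it is enough to show that $M_1=n!$.

Let $x_0=(A,a)$. The map $\gamma$ is birational, with affine coordinates $u_i=1/(A_i+B_i)$. Write $x_j=(A+\alpha_j,c_ja)$, where the $\alpha_j$ and $c_j$ are generic. Then $\overline V_1$ is the closure of a component of the affine curve
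$$\prod_{i=1}^n(1+\alpha_{ji}u_i)=c_j,\qquad j=1,\ldots,n-1.$$
In $(\PP^1)^n$ these equations define general members of a family of ample divisors without base points. Their intersection $\mathcal C$ is therefore a connected curve, and it avoids the points with two infinite coordinates. Its affine part is smooth, by generic smoothness with respect to the $c_j$.

On the divisor $u_i=\infty$ the equations become
$$\prod_{l\ne i}(1+\alpha_{jl}u_l)=0,\qquad j=1,\ldots,n-1.$$
A value of $u_l$ can annihilate a factor in only one equation. So the solutions correspond to the bijections between the equations and the variables $u_l$ with $l\ne i$, and all $(n-1)!$ of them are simple. Hence $\mathcal C$ is smooth, and so it is irreducible. A general linear form in $u_1,\ldots,u_n$ has $n\cdot(n-1)!$ simple poles on $\mathcal C$. Thus $M_1=n!$.
\end{proof}

\end{document}
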